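\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\del}[1]{\frac{\partial}{\partial #1}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{CP}^1}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The geometry of homogeneous equations]{The geometry of homogeneous third-order differential equations with single-valued solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC 2020 34M55, 34M45, 32M25, 32S65}

\begin{abstract}
We describe the Zariski closure of the generic orbit of every quasihomogeneous rational vector field on~$\CC^3$ whose solutions are single-valued. This extends Guillot's description of Chazy's equations. Either there is a rational first integral, or the vector field is of Halphen type and is attached to a Kleinian group. Exactly four Abelian surfaces occur as orbit closures carrying a linear flow. We also treat arbitrary threefolds. Finally, we prove that Chazy's equations IX and~X are the only homogeneous polynomial equations, of any order greater than two, whose generic orbit closure is a hypersurface birational to an Abelian variety with a linear flow.
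\end{abstract}
\maketitle

\section{Introduction}
Painlev\'e's method for finding the algebraic differential equations with single-valued solutions begins with the homogeneous ones, which arise from the others by rescaling. In order three, Chazy~\cite{chazy} determined the equations with this property in the family
\begin{equation}\label{eq:chazy}\phi'''=a_3\phi^4+a_2\phi^2\phi'+a_1(\phi')^2+\delta\phi\phi''.\end{equation}
With the numbering of~\cite{guillot-chazy}, they are the equations II and IV--X, and two series, XI and~XII, depending on an integer~$k$. Each gives a polynomial vector field~$V$ on~$\CC^3$ such that $[L,V]=V$, where $L$ is the diagonal linear vector field with weights~$1,2,3$.

The absence of multivalued solutions means that $V$ is \emph{semicomplete}~\cite{rebelo}: a path within an orbit is closed whenever the integral of the time form~$dt$ along it vanishes. A rational vector field is semicomplete if this holds on a Zariski open set where it is holomorphic. This property is birationally invariant.

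Guillot~\cite{guillot-chazy} found the Zariski closure of the generic orbit of Chazy's vector fields by integrating them one by one, using Cosgrove's solutions~\cite{cosgrove} for IX and~X. Apart from XII with~$k\geq 7$, which has no first integral, the closure is a rational or elliptic curve, or a surface. The surface is rational for II and IV--VI, ruled over an elliptic curve for~XI, and Abelian for IX and~X. These surfaces illustrate the following result, stated as in \cite[Theorem~1 and Proposition~2]{guillot-chazy}.

\begin{thm}[Guillot--Rebelo \cite{gui-reb}]\label{thm:gr} Let $W$ be a semicomplete rational vector field without rational first integrals on an algebraic surface. Up to a birational transformation, either
\begin{itemize}
\item $W$ is holomorphic on a rational surface, on an Abelian surface, or on a rational fibration over an elliptic curve (where it is transverse to the fibers), or
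\item the surface is a rational or elliptic fibration over a rational or elliptic curve, the poles of~$W$ lie in fibers, and $W$ is transverse to the generic fiber.
\end{itemize}
\end{thm}

Guillot later classified two families of semicomplete quadratic homogeneous vector fields on~$\CC^3$ with an isolated singularity~\cite{guillot-quad}. He met the same kinds of geometry, including four Abelian surfaces. He pointed out that no a priori description was available in the absence of a first integral. He suggested that the vector field might then always be of \emph{Halphen type}, that is, that $V$ and~$L$ might belong to a Lie algebra of rational vector fields isomorphic to~$\mathfrak{sl}(2,\CC)$. We will prove this for all quasihomogeneous rational vector fields on~$\CC^3$, whatever their degree, weights and singularities.

Let $X$ be an irreducible algebraic variety with a faithful algebraic action of~$\CC^*$, generated by~$L$. A function~$Q$ has \emph{weight}~$\ell$ if $L\cdot Q=\ell Q$. A non-zero rational vector field~$V$ is \emph{quasihomogeneous of weight~$m$} if $[L,V]=mV$ for a positive integer~$m$. By a generic orbit we mean one lying outside a countable union of proper subvarieties.

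The vector fields of Halphen type that will appear are classical (see~\cite{guillot-sl2} for their geometry). Let $\Gamma\subset\mathrm{PSL}(2,\CC)$ be a non-elementary Kleinian group acting freely and properly discontinuously on a domain~$\Omega\subset\PP$. Suppose that $\Omega/\Gamma$ is the complement of a finite set in a compact curve~$B$, and let $j:\Omega\to B$ be the projection. Let $m\in\{1,2\}$, and let $\eta\neq0$ be a rational one-form on~$B$ such that $j^*\eta=\vartheta(\zeta)^m d\zeta$ with $\vartheta$ meromorphic in~$\Omega$. The functions
\begin{equation}\label{eq:model}
j\left(\frac{at+b}{ct+d}\right),\quad w=(ct+d)^{-2/m}\,\vartheta\left(\frac{at+b}{ct+d}\right),\quad \frac{dw}{dt}\qquad (ad-bc=1)
\end{equation}
form the general solution of a rational vector field of weight~$m$ on~$B\times\CC^2$, the weights of the three factors being $0$, $1$ and~$m+1$. We call it a \emph{Halphen model}. Its \emph{singular points} are the points of~$B$ to which the projective structure of~$\Omega/\Gamma$ does not extend.

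Let $E_\mu=\CC/\langle1,\mu\rangle$, let $\rho$ be a primitive cubic root of unity, and let $\mathcal{J}$ be the Jacobian of the curve $y^2=x^5-1$. Our main result is the following.

\begin{thm}\label{thm:main} Let $V$ be a semicomplete quasihomogeneous rational vector field of weight~$m$ on~$\CC^3$. The Zariski closure of its generic orbit is one of the following.
\begin{itemize}
\item A rational or elliptic curve.
\item A level surface of a rational first integral of weight~$\ell>0$. Up to a birational transformation, this surface is
\begin{itemize}
\item a rational or elliptic fibration over a rational or elliptic curve, with $V$ holomorphic along the generic fiber and transverse to it;
\item a rational surface on which $V$ is holomorphic; or
\item one of the following Abelian surfaces, on which $V$ is holomorphic:
\begin{gather*}E_\rho^2\;\;(\ell=3,6,12),\qquad E_i^2\;\;(\ell=4,8,12),\\ E_{\sqrt{-2}}^2\;\;(\ell=8),\qquad \mathcal{J}\;\;(\ell=5,10).\end{gather*}
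\end{itemize}
\item The whole space. Then $V$ is birationally equivalent to a Halphen model with~$B=\PP$. If $V$ is polynomial and the coordinates have positive weights, the model has at most $m+2$ singular points; if moreover $m=1$, then $\Gamma$ is a hyperbolic triangle group.
\end{itemize}
All these possibilities, with all the listed values of~$\ell$, occur for~$m=1$. The bound $m+2$ is attained for $m=1$ and for~$m=2$.
\end{thm}

In particular, if the solutions are meromorphic in the whole plane, there is a rational first integral. Also, the four Abelian surfaces found in~\cite{guillot-quad} are the only possible ones.

A homogeneous equation $F(\phi,\phi',\phi'',\phi''')=0$ of higher degree in~$\phi'''$ gives a vector field on a threefold that need not be rational. In that generality one more geometry appears.

\begin{thm}\label{thm:threefold} Let $V$ be a semicomplete quasihomogeneous rational vector field without rational first integrals on a threefold~$X$. Let $S$ be the birational quotient of~$X$ by~$\CC^*$. Then either
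\begin{itemize}
\item $V$ is birationally equivalent to a Halphen model, or
\item there is a rational function~$\tau$ with $V\cdot\tau=1$, and $\tau V$ projects to a vector field~$W$ on~$S$ with $2i\pi$-periodic solutions. Up to a birational transformation, either $S$ is an Abelian surface and $W$ is holomorphic, or $S$ is a rational or elliptic fibration over an elliptic curve and $W$ projects to a non-zero holomorphic vector field on this curve.
\end{itemize}
Every Halphen model is semicomplete and has no rational first integral. The second case also occurs.
\end{thm}

Our last result concerns arbitrary orders. It shows that the geometry of equations IX and~X does not reappear.

\begin{thm}\label{thm:order} Let $V$ be a polynomial vector field on~$\CC^n$, $n\geq3$, quasihomogeneous for coprime positive weights $\nu_1,\dots,\nu_n$. Suppose that the Zariski closure of its generic orbit is a hypersurface, birational to an Abelian variety on which $V$ is holomorphic. Then either $n=3$ and $\sum\nu_i\leq6$, or $n=4$ and $\sum\nu_i\leq5$.

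Consequently, among the polynomial equations $\phi^{(n)}=P(\phi,\dots,\phi^{(n-1)})$, $n\geq 3$, that are homogeneous for a positive weight of~$\phi$, the only ones with this property are, up to rescaling, Chazy~IX and Chazy~X.
\end{thm}

We do not know whether some vector field on~$\CC^4$ satisfies the hypothesis of Theorem~\ref{thm:order}, and we do not obtain a full analogue of Theorem~\ref{thm:main} in higher dimensions.

We work with the affine structures that the time induces on the leaves of the quotient foliation, and with their ramification indices, as in~\cite{gui-reb}. We use a residue formula that extends the relation $\sum 1/d_i=1/6$ of~\cite[\S3]{guillot-chazy}. Deroin and Guillot~\cite{dg1,dg2} have used formulas of this kind to obstruct foliated affine and projective structures. Here the formula shows that a certain divisor is not big, which allows us to apply the classification of foliations due to Brunella, McQuillan and Mendes. The automorphisms of Abelian surfaces that we meet are in Fujiki's tables~\cite{fujiki}, and their orders also appear in~\cite{pereira}. The local computation in the proof of Theorem~\ref{thm:order} is the one behind the Reid--Tai criterion, which Koll\'ar and Larsen applied to quotients of Abelian varieties~\cite{kl}.

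\section{The affine structure along the leaves}\label{sec:affine}

Let $V$ be a semicomplete quasihomogeneous vector field of weight~$m$ on a threefold~$X$. Since the action is faithful, $\CC(X)=\CC(S)(w)$, where $S$ is a smooth projective surface and $w$ has weight one. We suppose that $V$ is not everywhere collinear with~$L$, for otherwise its orbits are algebraic curves. Then $V$ projects to a foliation~$\FF$ on~$S$.

Let $Z$ be a local holomorphic vector field with isolated zeros generating~$\FF$. Write $V=w^m(fZ+f_0L)$, with $f$ and~$f_0$ meromorphic on an open subset of~$S$. The time~$t$ along an orbit is a local coordinate on the corresponding leaf, well defined up to affine maps. Since $Z\cdot t=1/(fw^m)$, this affine structure is described by the meromorphic function
$$g=\frac{Z\cdot(Z\cdot t)}{Z\cdot t}=-\frac{Z\cdot f+mf_0}{f}.$$
If $Z$ is multiplied by a unit~$v$, then $g$ becomes $vg+Z\cdot v$. Thus the poles of~$g$ form a well-defined curve~$D\subset S$. Let $S^*$ be the complement of~$D$ and of the singular points of~$\FF$. Semicompleteness gives the following property.

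\smallskip
(U) \emph{If the continuation of~$t$ along a path in a leaf of~$\FF|_{S^*}$ takes the same value at both ends, the path is closed.}
\smallskip

Indeed, paths within a suitable Zariski open subset of~$S$ lift to orbits of~$V$, so (U) holds for them. A path violating~(U) could be pushed to a nearby leaf meeting this open set, and then perturbed into the set. Since $t$ is a local coordinate, the ends could be adjusted so that the new path still violates~(U).

By~(U), $t$ is injective on every disk embedded in a leaf of~$\FF|_{S^*}$. Bieberbach's inequality for univalent functions then gives
\begin{equation}\label{eq:koebe}|g(q)|\leq 4/r\end{equation}
whenever the solution of~$Z$ starting at~$q$ embeds the disk of radius~$r$ into~$S^*$. In particular, $g$ is bounded near the generic point of any invariant curve. Hence \emph{no component of~$D$ is invariant}.

\subsection*{Ramification indices} The following local description is known (compare~\cite{gui-reb}).

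\begin{lem}\label{lem:index} Let $t(x)$ be a multivalued local biholomorphism on a punctured disk around~$0$, satisfying~{\rm(U)}, and such that $t''/t'$ is single-valued and meromorphic at~$0$. After an affine change of~$t$ and a holomorphic change of~$x$, either $t=x^{1/n}$ with $n\in\ZZ\setminus\{0\}$, or $t=\log x$.
\end{lem}

\begin{proof} Bieberbach's inequality on the disk of center~$x$ and radius~$|x|$ shows that $t''/t'$ has at most a simple pole. Call its residue~$a-1$. If $a=0$, we are in the second case. Otherwise, up to an additive constant, $t=x^av(x)+c\log x$. Here $v$ is a unit, and $c=0$ unless $a$ is a negative integer.

Let $T(\xi)=t(e^\xi)$. As $\xi\to-\infty$, the ratio $T(\xi+\delta)/T(\xi)$ tends to~$e^{a\delta}$, locally uniformly in~$\delta$. By Hurwitz's theorem, $T(\xi+\delta)=T(\xi)$ for some $\delta=\delta(\xi)$ tending to~$2i\pi/a$. By~(U), $\delta\in2i\pi\ZZ$. Thus $n=1/a$ is an integer, $\delta=2i\pi n$ for $\xi\ll0$, and~$c=0$.
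\end{proof}

We call $n$ the \emph{index}, and set $n=\infty$ in the logarithmic case. The residue of $t''/t'$ is~$1/n-1$. The Schwarzian derivative $\{t,x\}$ equals $\frac12(1-n^{-2})x^{-2}+O(x^{-1})$, and it is holomorphic if~$n=\pm1$. Every point~$q$ of the normalization of an invariant curve has an index~$n_q$.

\subsection*{A good model} Let $K$ be the canonical divisor of~$\FF$. By Seidenberg's theorem we may suppose that $\FF$ is \emph{reduced}. This means that each singular point is either a saddle-node or has two non-zero eigenvalues whose ratio is not in~$\mathbf{Q}^+$. Further blow-ups preserve this condition. Their exceptional curves are invariant, so they add no components to~$D$.

The number of tangencies of~$\FF$ with~$D$ is $(K+D)\cdot D\geq0$. Blowing up a point of multiplicity~$\mu$ on~$D$ lowers it by~$\mu^2$ if the point is singular for~$\FF$, and by $\mu^2-\mu$ otherwise. If $D$ is smooth and tangent to~$\FF$ at a regular point, its strict transform passes through a singular point, so a second blow-up lowers the number. We may therefore suppose that \emph{$D$ is smooth, avoids the singular points of~$\FF$ and is everywhere transverse to~$\FF$}.

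Near a point of a component~$D_i$, take coordinates in which $Z=\partial/\partial x$ and $D_i=\{x=0\}$. Lemma~\ref{lem:index} shows that $g-(1/n_i-1)/x$ is holomorphic. The index~$n_i$ is constant along~$D_i$, since the residue is holomorphic and takes countably many values. Set
$$\Delta=\sum_i\left(1-\frac1{|n_i|}\right)D_i.$$
The components of index~$-1$ do not appear in~$\Delta$.

\subsection*{The residue formula} At a singular point~$p$, write $Z=Z_1\partial/\partial x+Z_2\partial/\partial y$ and consider the Grothendieck residue
$$r_p=\operatorname{Res}_p\frac{g^2\,dx\wedge dy}{Z_1Z_2}.$$
It does not depend on the choice of~$Z$.

\begin{lem}\label{lem:sing} If $g(p)=0$, then $r_p=0$. If $g(p)\neq0$, then $p$ is not a saddle-node, and the indices $n,n'$ of its two separatrices are finite and have opposite signs. In this case $r_p=1/(nn')<0$, and the Camacho--Sad index of the first separatrix is~$n'/n$.
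\end{lem}

\begin{proof} Suppose that the eigenvalues $\lambda,\lambda'$ are non-zero. Then $r_p=g(p)^2/(\lambda\lambda')$. Computing $g$ along each separatrix gives
\begin{equation}\label{eq:gp}g(p)=\lambda/n=\lambda'/n'.\end{equation}
Since $\lambda'/\lambda\notin\mathbf{Q}^+$, the assertions follow.

Suppose now that $p$ is a saddle-node. Choose $Z$ and the coordinates so that $Z\cdot y=y^{k+1}$, $k\geq1$, and the formal weak separatrix is $x=\hat h(y)$. There is a leaf $x=h(y)$, defined over a sector with vertex at~$y=0$, with $h$ asymptotic to~$\hat h$~\cite{hkm}. Let $y_0$ be a small point on the bisector. The solution $y_0(1-ky_0^ks)^{-1/k}$ is injective and stays in the sector for $|s|<c|y_0|^{-k}$, where $c>0$ is independent of~$y_0$. By~(\ref{eq:koebe}), $g(h(y_0),y_0)=O(y_0^k)$.

Thus $g$ belongs to the formal ideal $(x-\hat h,y^k)$. It follows that $g(p)=0$ and that $g^2\in(x-\hat h,y^{k+1})=(Z_1,Z_2)$. Hence~$r_p=0$.
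\end{proof}

We now use the formula of Carrell and Lieberman~\cite{cl}. It says that if a line bundle~$\mathcal{L}$ on~$S$ has a holomorphic connection along~$\FF$, given in local frames by $\nabla_Ze=\gamma e$, then
$$c_1(\mathcal{L})^2=\sum_p\operatorname{Res}_p\frac{\gamma^2\,dx\wedge dy}{Z_1Z_2}.$$

\begin{lem}\label{lem:residue} We have $(K+\Delta)^2=\sum_pr_p$.\end{lem}

\begin{proof} Declaring $dt$ to be flat defines a meromorphic connection on~$K$ along~$\FF$. In the frame dual to~$Z$ its coefficient is~$-g$. Let $\Delta'=\sum(1-1/n_i)D_i$, and let $N>0$ be an integer such that $N\Delta'$ is integral. By the expression of~$g$ near~$D_i$, the induced connection on $N(K+\Delta')$ is holomorphic. Hence $(K+\Delta')^2=\sum r_p$.

The $D_i$ are disjoint, and $K\cdot D_i=-D_i^2$ by transversality. So for all numbers~$e_i$,
$$\Big(K+\sum(1-e_i)D_i\Big)^2=K^2+\sum(e_i^2-1)D_i^2.$$
This is even in each~$e_i$, and therefore $(K+\Delta)^2=(K+\Delta')^2$.
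\end{proof}

\section{The geometry of the foliation}\label{sec:foliation}

In this section we suppose that $\FF$ has no rational first integral. We need the following facts from the birational theory of foliations; see~\cite{mcq} and \cite[\S\S2, 4--7, 9]{bru}. They concern a reduced foliation without rational first integrals on a projective surface with cyclic quotient singularities. At these singularities the foliation is assumed to be regular in the orbifold sense.

\begin{enumerate}
\item[(F1)] The canonical divisor~$K$ of the foliation is pseudoeffective. If an irreducible curve~$C$ is not invariant, then $(K+C)\cdot C\geq0$, with equality exactly when $C$ is transverse to the foliation. If $C$ is invariant, then $C^2$ is the sum of its Camacho--Sad indices.
\item[(F2)] An irreducible curve with $K\cdot C<0$ is smooth, rational and invariant. It contains exactly one singular point of the foliation, which is not a saddle-node. Contracting it gives a foliated surface of the same kind, with the foliation regular at the new point. Repeating this contracts exactly the support of the negative part of~$K$. The result is the \emph{nef model}~$S_0$, whose foliation has nef canonical divisor~$K_0$.
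\item[(F3)] If $K_0^2=0$, one of the following holds.
\begin{itemize}
\item $K_0\equiv0$. There is a finite cover $Y\to S_0$, with $Y$ smooth and unramified off a finite set, on which the foliation is generated by a holomorphic vector field with isolated zeros.
\item $K_0$ has Iitaka dimension one.
\item No multiple of~$K_0$ has sections, $K_0\not\equiv0$, and the foliation is Hilbert modular. That is, a Zariski open subset of~$S_0$ is the quotient of the bidisk~$\mathbf{H}^2$ by an irreducible lattice $\Lambda\subset\mathrm{PSL}(2,\mathbf{R})^2$, and the leaves are given by $z_2=\text{const}$.
\end{itemize}
\end{enumerate}

\begin{prop}\label{prop:notbig} The divisor $K+\Delta$ is not big.\end{prop}

\begin{proof} We perform some of the contractions of~(F2). On each surface obtained in this way, let $P$ be the direct image of~$K+\Delta$. We show by induction that:
\begin{enumerate}
\item[(a)] $P^2=\sum r_p$, the sum being over the remaining singular points of the foliation;
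\item[(b)] for every irreducible invariant curve~$C$, with normalization~$\hat C$,
$$P\cdot C=-\chi(\hat C)+\sum_{q\in\hat C}\epsilon_q.$$
Here $\epsilon_q$ is the order of vanishing of~$Z|_{\hat C}$ if $q$ lies over a remaining singular point of the foliation, and $\epsilon_q=1-1/|n_q|$ otherwise.
\end{enumerate}
On~$S$, (a) is Lemma~\ref{lem:residue}. Property (b) follows from the Poincar\'e--Hopf formula on~$\hat C$ and the transversality of~$D$.

Suppose that $P\cdot C<0$ for an irreducible curve~$C$. Since $P$ is pseudoeffective, $C^2<0$. The coefficients of~$\Delta$ are at most one. So if $C$ were not invariant, we would have $P\cdot C\geq(K+C)\cdot C\geq0$. Thus $C$ is invariant, $\Delta\cdot C\geq0$, and $K\cdot C<0$. Hence $C$ is as in~(F2). Let $p$ be the singular point of the foliation on it. By~(b),
$$0>P\cdot C=-1+\sum_{q\neq p}\left(1-\frac1{|n_q|}\right).$$
There is therefore a point $q_0\neq p$, of finite index, such that $|n_q|=1$ for all $q\neq p,q_0$. We have $P\cdot C=-1/|n_{q_0}|$.

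Take a coordinate~$x$ on~$C$ with $x(q_0)=0$ and~$x(p)=\infty$. The quadratic differential $\{t,x\}dx^2$ is holomorphic on~$\CC^*$ and has at most double poles at $0$ and~$\infty$. It is thus a constant multiple of~$dx^2/x^2$. Consequently the index~$n$ of~$C$ at~$p$ satisfies~$|n|=|n_{q_0}|$. By~(\ref{eq:gp}), $g(p)\neq0$. Let $n'$ be the index of the other separatrix at~$p$. By Lemma~\ref{lem:sing} and~(F1), $C^2=n'/n$.

Now contract~$C$. The pull-back of the new divisor is
$$P-\frac{P\cdot C}{C^2}\,C=P-\frac1{|n'|}\,C.$$
Its square is $P^2-1/(nn')=P^2-r_p$, so (a) is preserved. Another invariant curve can meet~$C$ only at~$p$, transversely, along the second separatrix. If it does, its intersection number with the divisor drops by~$1/|n'|$. The corresponding~$\epsilon_q$ changes from~$1$ to~$1-1/|n'|$, so (b) is preserved too.

After finitely many steps $P$ is nef. By~(a) and Lemma~\ref{lem:sing}, $P^2\leq0$. Thus $P$ is not big, and neither is~$K+\Delta$.
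\end{proof}

\begin{prop}\label{prop:two} Either $\Delta=0$ and $K_0\equiv0$, or there is a fibration $S\to B$ with connected fibers whose generic fiber is transverse to~$\FF$ and disjoint from~$\Delta$.\end{prop}

\begin{proof} Let $\pi:S\to S_0$ be the nef model and $\Delta_0=\pi_*\Delta$. The effective divisor $K-\pi^*K_0$ contains every exceptional curve. So $\pi^*(K_0+\varepsilon\Delta_0)\leq K+\Delta$ for small~$\varepsilon>0$, and $K_0+\varepsilon\Delta_0$ is not big. A pseudoeffective divisor of positive square is big, so $K_0^2=K_0\cdot\Delta_0=0$. By~(F1), the components of~$\Delta_0$ then have non-negative square. Hence $\Delta_0$ is nef and~$\Delta_0^2=0$.

Suppose that the nef divisor $M=K_0+\Delta_0$ has Iitaka dimension one. Its Iitaka fibration is a morphism, and the generic fiber~$F$ satisfies $K_0\cdot F=\Delta_0\cdot F=0$. This fiber is not invariant, since there is no first integral. By~(F1) it is transverse to the foliation, and we are done. This covers the second case of~(F3).

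It also covers the first case when~$\Delta\neq0$. Indeed, a component of the preimage of~$\Delta_0$ in~$Y$ is moved by the flow, so it is nef. Its square vanishes, because $\Delta_0$ is not big. Its distinct translates are disjoint, and are therefore fibers of a fibration. Hence $\Delta_0$, and with it~$M$, has Iitaka dimension one.

It remains to exclude Hilbert modular foliations. Both projections of~$\Lambda$ are dense in~$\mathrm{PSL}(2,\mathbf{R})$. A holomorphic one-form on~$S$ vanishes on the leaves, since $K$ has no sections. Being closed, it lifts to an invariant form $h(z_2)dz_2$, which is zero by density. So numerical and linear equivalence of $\mathbf{Q}$-divisors coincide on~$S$. If $\Delta_0\neq0$, the Hodge index theorem makes $\Delta_0$ numerically proportional to~$K_0$, and a multiple of~$K_0$ has a section. Hence~$\Delta=0$.

The Schwarzian derivative $\{t,z_1\}$ is now holomorphic on~$\mathbf{H}^2$ off a discrete set, and so everywhere. It is a Hilbert modular form of weight~$(4,0)$, and such forms vanish~\cite[Ch.~I, \S4]{freitag}. On each leaf, $t$ is therefore a M\"obius function of~$z_1$. Its pole defines a holomorphic map $h:\mathbf{H}\to\PP$ such that $h\circ\gamma_2=\gamma_1\circ h$ for all $(\gamma_1,\gamma_2)\in\Lambda$. This map is not constant, since the first projection of~$\Lambda$ fixes no point of~$\PP$. Take distinct elements of~$\Lambda$ with $\gamma_2\to1$. Then $\gamma_1\circ h\to h$, so $\gamma_1\to1$. This contradicts the discreteness of~$\Lambda$.
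\end{proof}

\section{The vector fields without first integrals}\label{sec:dense}

We prove Theorem~\ref{thm:threefold}. Suppose that $V$ has no rational first integral. Then neither has~$\FF$, and Proposition~\ref{prop:two} applies. We extend $V$ and~$L$ to derivations of the algebraic closure of~$\CC(X)$, and denote by a prime the derivative along~$V$. An algebraic function with $y'=0$ is constant, because the coefficients of its minimal polynomial are first integrals.

\begin{lem}\label{lem:tau} Let $y\neq0$ be an algebraic function on~$X$, of weight~$-m$, such that~$y'''=0$. Then $y$ is a constant multiple of a rational function~$\tau$ with~$\tau'=1$.\end{lem}

\begin{proof} The function $y''$ is constant and has weight~$m$, so it vanishes. Thus $y'$ is constant, and it is not zero because $y$ has non-zero weight. Let $\tau=y/y'$. The difference between $\tau$ and any of its conjugates is a constant of weight~$-m$. Hence $\tau$ equals its conjugates and is rational.
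\end{proof}

When such a~$\tau$ exists, $\tau V$ commutes with~$L$ and projects to a vector field~$W$ on~$S$, whose time is~$\log\tau$. By~(U), its solutions are $2i\pi$-periodic.

\subsection*{The numerically trivial case} \emph{If $\Delta=0$ and $K_0\equiv0$, we are in the second case of Theorem~\ref{thm:threefold}.}
Let $s$ be the time of the holomorphic vector field on~$Y$ given by~(F3). The function $\{t,s\}$ is holomorphic on~$Y$ off a finite set, so it is constant. The function $y=dt/ds$ is algebraic on~$X$ and has weight~$-m$. We have $\{t,s\}=yy''-\frac12(y')^2$, and differentiating gives~$y'''=0$.

By Lemma~\ref{lem:tau}, $\tau$ exists, and $W$ lifts to a constant multiple of~$\partial/\partial s$. Thus $W$ is holomorphic on~$S_0$ and on its minimal resolution. This resolution is one of the surfaces in the first item of Theorem~\ref{thm:gr}. If it were rational, the flow of~$W$ would give a holomorphic homomorphism from~$\CC^*$ to a linear algebraic group. Such a homomorphism is algebraic, and $\FF$ would have a first integral. This proves the claim.

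\subsection*{The group of a transverse fibration} \emph{In the other case of Proposition~\ref{prop:two}, the base is uniformized by a Kleinian group.}
Choose a non-constant~$u\in\CC(B)$. The rational function $R=\{t,u\}$ on~$S$ is holomorphic along the generic fiber~$F$, so~$R\in\CC(B)$. Remove a finite set from~$B$ to obtain a curve~$B^0$ on which $u$ is a local coordinate and $R$ is holomorphic. We may also require the fibers over~$B^0$ to be smooth, transverse to~$\FF$, disjoint from~$\Delta$ and not contained in~$D$.

Over the universal cover~$\tilde B$ of~$B^0$, the surface becomes $\tilde B\times F$ with the horizontal foliation. Let $\zeta:\tilde B\to\PP$ be a solution of $\{\zeta,u\}=R$, let $\Omega$ be its image, and let $\Gamma\subset\mathrm{PSL}(2,\CC)$ be its monodromy group. On the leaf $\tilde B\times\{e\}$, the time~$t$ is a M\"obius function of~$\zeta$. Let $h(e)$ be its pole. The map $h:F\to\PP$ is equivariant under~$\pi_1(B^0)$. It is holomorphic, since
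\begin{equation}\label{eq:xi}\xi:=\frac{u''}{(u')^2}=-\frac{t_{uu}}{t_u}=-\frac{\zeta_{uu}}{\zeta_u}+\frac{2\zeta_u}{\zeta-h}\end{equation}
is a rational function on~$S$.

By~(U), two points of~$\tilde B$ with the same image under~$\zeta$ lie over the same point of~$B^0$. (Use a leaf on which $t$ is finite at these points, after perturbing them if necessary.) The covering $\tilde B\to B^0$ thus factors as~$j\circ\zeta$, where $j:\Omega\to B^0$ is a local biholomorphism whose fibers are the orbits of~$\Gamma$. Over a disk in~$B^0$, the branches of~$\zeta$ are sections of~$j$, so their images are equal or disjoint. Hence $\Gamma$ acts freely and properly discontinuously on~$\Omega$, with quotient~$B^0$.

Since $\zeta$ is injective on disks, the Kraus--Nehari inequality shows that its Schwarzian derivative has at most double poles at the punctures. So the equation $\psi_{uu}+\frac12R\psi=0$ has regular singularities.

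\subsection*{Elementary groups} \emph{If $\Gamma$ is elementary, we are in the second case of Theorem~\ref{thm:threefold}.}
A subgroup of finite index preserves a non-zero holomorphic vector field on~$\PP$. Write its pull-back by~$\zeta$ as~$y_0\,\partial/\partial u$. The function $y_0$ is a quadratic form in the solutions~$\psi$ and has finitely many branches. It is therefore algebraic over~$\CC(B)$.

Along an orbit, this vector field is $y\,\partial/\partial t$ with~$y=y_0/u'$. Since $t$ is a M\"obius function of~$\zeta$, $y$ is a polynomial in~$t$ of degree at most two. Lemma~\ref{lem:tau} gives~$\tau$. The rational function $\tau u'$ is a constant multiple of~$y_0$. It belongs to~$\CC(B)$, since this field is algebraically closed in~$\CC(X)$. So $W$ projects to a non-zero rational vector field~$W_B$ on~$B$.

On a leaf, $\tau$ determines~$\zeta$, and hence the point of~$B$. Thus $W_B$ has single-valued $2i\pi$-periodic solutions, and in particular has no poles. If $B$ were rational, $W_B$ would be $kv\,\partial/\partial v$ for some coordinate~$v$ and some integer~$k\neq0$. Then $v\tau^{-k}$ would be a first integral. Hence $B$ is elliptic. Finally, $F$ has genus at most one, because a foliation transverse to a fibration of higher genus has a rational first integral~\cite[\S7]{bru}.

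\subsection*{Non-elementary groups} \emph{If $\Gamma$ is non-elementary, $V$ is a Halphen model.}
The group has no finite orbit in~$\PP$. So $h$ is not constant and has no critical values: it is an isomorphism. By~(\ref{eq:xi}), $\CC(S)=\CC(B)(\xi)$. Moreover, no curve dominating~$B$ is invariant.

Since $u'$ has weight~$m$, we have $w^m=fu'$ with~$f\in\CC(S)$. Let $C\subset S$ be an irreducible curve dominating~$B$. Take a small loop in a generic leaf around a point of~$C$. The integral of~$dt$ along it vanishes, so $w$ is single-valued along it by semicompleteness.

If $C$ is not the section~$\xi=\infty$, then $u'=du/dt$ is finite and non-zero at that point, and so $m$ divides~$\ord_Cf$. Thus $f$ is the product of an $m$th power and an element of~$\CC(B)$. After changing~$w$, we may suppose that $f\in\CC(B)$. On the section $\xi=\infty$, the function $t$ has a simple pole and $u'$ a double zero. Therefore $m$ divides~$2$.

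The relation $mw'/w=(f_u/f+\xi)u'$ gives $\CC(X)=\CC(B)(w,w')$. Let~$\eta=f\,du$. A generic loop in~$\Omega$ gives a path in an orbit along which the integral of~$dt$ vanishes, so $w$ returns to its initial value. Hence $j^*\eta/d\zeta$ has a meromorphic $m$th root~$\vartheta$, and the solutions are given by~(\ref{eq:model}).

\subsection*{The converse} \emph{Both cases of Theorem~\ref{thm:threefold} occur.}
Take the data of a Halphen model. The Schwarzian derivative $R=\{\zeta,u\}$ is rational on~$B$, again by the Kraus--Nehari inequality. The functions~(\ref{eq:model}) are the solutions of
$$\{u,t\}+R\,(u')^2=0,\qquad w^m=(\eta/du)\,u',$$
which defines a rational vector field on~$B\times\CC^2$. Along an orbit, $t$ is a M\"obius function of~$\zeta$, and $\zeta$ determines the point. So the vector field is semicomplete.

Along the solution~(\ref{eq:model}) we have $\zeta'=(a-c\zeta)^2$ and $w=(a-c\zeta)^{2/m}\vartheta(\zeta)$. Evaluating a rational first integral at a fixed generic~$\zeta$ gives a rational function of~$(a,c)$. Each element of~$\Gamma$ has a lift to~$\mathrm{SL}(2,\CC)$ that, acting on the left on the matrix, leaves the solution unchanged. These lifts generate a Zariski dense subgroup, so the function is constant.

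For the second case, let $A$ be a simple Abelian surface and $W\neq0$ a holomorphic vector field on it such that $2i\pi W$ is a period. On $A\times\CC^*$, the vector field $\partial/\partial\tau+W/\tau$ is semicomplete and has weight one for $L=-\tau\,\partial/\partial\tau$. The Zariski closure of an orbit is a coset of an algebraic subgroup that surjects onto both factors. It is thus the whole threefold. This finishes the proof of Theorem~\ref{thm:threefold}.

\section{The geometry of the vector fields on $\CC^3$}\label{sec:c3}

We prove Theorem~\ref{thm:main}. The surface~$S$ is now unirational, hence rational. The codimension of the closure of the generic orbit is the transcendence degree of the field~$\mathcal{K}$ of rational first integrals~\cite{bonnet}. If this closure is a curve, $V$ has no poles on its normalization, by semicompleteness. The curve is then rational or elliptic. Both kinds occur in Chazy's list~\cite{guillot-chazy}.

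\subsection*{Level surfaces} \emph{If the closure is a surface, then $\mathcal{K}=\CC(Q)$ with $Q$ of positive weight.}
The field $\mathcal{K}$ is the function field of a curve with an action of~$\CC^*$. It suffices to show that this action is not trivial. Suppose that it is. Then $\FF$ is a fibration, and on a generic fiber~$C$ the residue theorem gives
$$\sum_q(1-1/n_q)=\chi(C).$$
All terms are non-negative, so $C$ is rational or elliptic.

If $C$ is rational, the monodromy of~$dt$ is generated by roots of unity. Then $dt$ is algebraic on~$C$, and so is~$w$. The orbits of~$V$ are algebraic curves, contrary to our assumption.

If $C$ is elliptic, all indices equal one. In a linear coordinate~$v$ on~$C$, the function $t_{vv}/t_v$ is a constant~$c$. It is non-zero for generic~$C$, for otherwise the orbits would again be algebraic. Thus $t=e^{cv}$, and by~(U) the form $c\,dv$ has the period~$2i\pi$. This form is canonically attached to~$C$ and varies holomorphically with it. So the unique class in $H_1(C,\ZZ)$ with period~$2i\pi$ is invariant under monodromy. By the invariant cycle theorem, $H^1(S,\mathbf{Q})\neq0$, which is impossible. This proves the claim.

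Let $\ell$ be the weight of~$Q$. Since $\mathcal{K}$ is algebraically closed in the field of rational functions, $\Sigma=Q^{-1}(1)$ is irreducible. Theorem~\ref{thm:gr} applies to~$W=V|_\Sigma$. A primitive $\ell$th root of unity in~$\CC^*$ induces an automorphism~$\sigma$ of~$\Sigma$ of order~$\ell$. It multiplies $W$ by a constant, and $\Sigma/\langle\sigma\rangle$ is birational to~$S$.

Conversely, let $W$ be a semicomplete vector field without first integrals on a surface~$\Sigma$. Let $\sigma$ be an automorphism of order~$\ell$, with rational quotient, multiplying $W$ by a primitive $\ell$th root of unity. Make $\sigma$ act on~$\Sigma\times\CC^*$ so as to preserve~$sW$, where $s$ is the coordinate on~$\CC^*$. On the quotient we get a semicomplete vector field of weight one with level surface~$\Sigma$. This quotient is equivariantly birational to~$\CC^3$ with the weights~$1,2,3$.

\subsection*{Abelian surfaces} \emph{Exactly four occur with a holomorphic vector field.}
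We state the first step in any dimension, as it will be used again.

\begin{lem}\label{lem:cyclo} Let $W$ be a holomorphic vector field with Zariski dense orbits on an Abelian variety~$A$. Let $\sigma$ be an automorphism of order~$\ell$ that multiplies $W$ by a constant and has rational quotient. Then $\sigma$ has a fixed point, and all its eigenvalues are primitive $\ell$th roots of unity.\end{lem}

\begin{proof} There is no invariant holomorphic one-form, so $1$ is not an eigenvalue. Hence $\sigma$ has a fixed point, which we take as origin. Let $\Phi$ be the cyclotomic polynomial of the eigenvalue of~$W$. The kernel of~$\Phi(\sigma)$ is an algebraic subgroup tangent to~$W$, so it is all of~$A$.
\end{proof}

Let $A$ be a surface, and let $\alpha,\alpha^k$ be the eigenvalues of~$\sigma$. Since $H_1(A,\ZZ)$ is a $\ZZ[\alpha]$-module, Euler's function $\varphi(\ell)$ divides~$4$. There is no invariant holomorphic two-form, so $k\not\equiv-1\pmod\ell$. In particular,~$\ell>2$. All the rings appearing below are principal ideal domains. So if one of the imaginary quadratic ones acts by homotheties, $A$ is the square of the corresponding elliptic curve.

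If $\ell\in\{3,4,6\}$, then $\sigma$ is a homothety, and $A$ is $E_\rho^2$, $E_i^2$ or~$E_\rho^2$ respectively. If $\varphi(\ell)=4$, then $A$ is the quotient of~$\CC^2$ by~$\ZZ[\alpha]$, embedded by $\alpha\mapsto(\alpha,\alpha^k)$ with~$k\not\equiv\pm1$. For $\ell=5$ and~$10$ this gives a single torus, up to exchanging the coordinates. It is~$\mathcal{J}$, which has such an automorphism. The remaining cases are:
$$\begin{array}{c|cccc}
(\ell,k)&(8,3)&(8,5)&(12,5)&(12,7)\\ \hline
\text{homothety}&\sigma+\sigma^3&\sigma^2&\sigma^3&\sigma^4\\
A&E_{\sqrt{-2}}^2&E_i^2&E_i^2&E_\rho^2
\end{array}$$

Conversely, in every case we may take $1\leq k\leq\ell-2$. The quotient singularity $\frac1\ell(1,k)$ at the origin is then not canonical. So no pluricanonical form of~$A$ descends to a resolution of~$A/\langle\sigma\rangle$. Neither does any one-form, and the quotient is rational by Castelnuovo's criterion. Take for~$W$ an eigenvector of~$\sigma$, generic if $\sigma$ is a homothety. It is not tangent to an elliptic curve; when $\varphi(\ell)=4$, this is because $\sigma$ would act on that curve with order~$\ell$. The preceding construction thus realizes all the listed pairs~$(A,\ell)$.

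\subsection*{Fibrations} \emph{The other surfaces also occur.}
Chazy~IV gives a holomorphic vector field on a rational surface. Chazy~II, and Chazy~XI with~$k=1$, give rational fibrations over a rational and an elliptic curve~\cite{guillot-chazy}. For elliptic fibrations, apply the construction with $\sigma(x,y)=(ix,iy)$ to
$$\del{x}+x^4\del{y}\;\text{ on }\PP\times E_i,\qquad \del{x}+\wp(x)^2\del{y}\;\text{ on }E_i\times E_i.$$
Both quotients are rational. In both cases $y$ is a single-valued meromorphic function of~$x$ with a pole (at infinity in the first). So the vector fields are semicomplete and their generic orbits are not algebraic.

\subsection*{Zariski dense orbits} \emph{The vector field is a Halphen model. If it is polynomial, the model has at most $m+2$ singular points.}
Since $S$ is rational, the second case of Theorem~\ref{thm:threefold} is excluded and~$B=\PP$.

Suppose that $V$ is polynomial and that the weights are positive. A coordinate~$u$ on~$B$ is the quotient $F/G$ of two coprime polynomials of the same weight~$\delta\geq1$. The polynomial $J=GF'-FG'$ is non-zero and has weight~$2\delta+m$. Up to a constant, it depends only on the pencil spanned by $F$ and~$G$.

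Suppose that $u=0$ is a singular point of the model, and let $H$ be an irreducible factor of~$F$ of multiplicity~$e$. If $\{H=0\}$ is invariant, $H^e$ divides~$J$. If not, $H^{e-1}$ divides~$J$ and~$e\geq2$. Indeed, for $e=1$ the function $u$ would be a local coordinate on an orbit crossing~$\{H=0\}$, and $\{t,u\}$ would be holomorphic at~$u=0$.

So the greatest common divisor of $F$ and~$J$ has weight at least~$\delta/2$, and at least $(\delta+1)/2$ unless $F$ is a square. At most one member of the pencil is a square, because $\CC(u)$ is algebraically closed in the field of rational functions. If there are $N$ singular points, we obtain $N\delta/2+(N-1)/2\leq2\delta+m$, that is,
$$(N-4)\delta+N\leq2m+1.$$
For $m\in\{1,2\}$ this gives~$N\leq m+2$.

If $m=1$, then $N=3$, since $\Gamma$ is not cyclic. At each singular point, send a fixed point of the local monodromy to~$\infty$ and apply Lemma~\ref{lem:index} to~$\zeta$. The exponent differences are $1/n_1$, $1/n_2$, $1/n_3$, with $n_i\in\{2,3,\dots,\infty\}$. Hence $\zeta$ is a Schwarz triangle map and $\Gamma$ is the triangle group~$(n_1,n_2,n_3)$. It is hyperbolic because it is non-elementary.

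For $m=1$, the bound is attained by Chazy~XII with~$k\geq7$. For $m=2$, let $p(u)=u(u-1)(u-a)$ with $a\neq0,1$, let $P=y^3p(x/y)$, and consider
$$V=(xz+P)\del{x}+yz\del{y}+\big(z^2-(x+\lambda y)P\big)\del{z},$$
with weights~$1,1,2$. For $u=x/y$ we find
$$u'=y^2p(u),\qquad (p\,y_u)_u+(u+\lambda)y=0.$$
Thus $t$ is a quotient of two solutions of this linear equation. The equation has four singular points, all with exponent difference zero, and $\lambda$ is its accessory parameter. Choose $\lambda$ so that it gives a Fuchsian or quasi-Fuchsian uniformization of the four-punctured sphere. Then $\Omega$ is simply connected and $j^*(du/p)$ has neither zeros nor poles. So $V$ is a Halphen model, with $w=y$ and~$\eta=du/p$. This finishes the proof of Theorem~\ref{thm:main}.

\section{Equations of higher order}\label{sec:order}

We prove Theorem~\ref{thm:order}. An Abelian variety contains no rational curves, so the closure of the generic orbit is not preserved by~$\CC^*$. The field of first integrals is thus~$\CC(Q)$, with $Q$ of weight~$\ell>0$. Let $A$ be the Abelian variety birational to~$Q^{-1}(1)$, and define $W$ and~$\sigma$ as in Section~\ref{sec:c3}. Lemma~\ref{lem:cyclo} applies.

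Let $Y$ be the normalization of~$\CC^n$ in the extension~$s^\ell=Q$. The formula $(x,s)\mapsto s^{-1}\cdot x$ defines a rational map $\alpha:Y\dashrightarrow A$. As $A$ is Abelian, $\alpha$ is holomorphic on the smooth part of~$Y$. The zeros and poles of~$Q$ are invariant, so $V$ lifts holomorphically to this smooth part. If $\omega$ is a holomorphic one-form on~$A$ with $\omega(W)=1$, then $\alpha^*\omega(V)=s^m$. Therefore $s$ has no poles, and $Q$ is a polynomial.

The pull-back by~$\alpha$ of a volume form on~$A$ is invariant by~$L$, and its contraction with~$L$ vanishes. It can be written as $G\,i_L(dx_1\wedge\dots\wedge dx_n)$, where $G^\ell$ is rational and $G$ has weight~$-\sum\nu_i$. Let $H$ run through the irreducible quasihomogeneous polynomials, up to constants, and let $\nu(H)$ be the weight of~$H$. Then
\begin{equation}\label{eq:weights}\sum_i\nu_i=-\sum_H\ord_H(G)\,\nu(H),\qquad \ell=\sum_H\ord_H(Q)\,\nu(H).\end{equation}

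Fix~$H$ and let $e=\ord_HQ$. The ramification index of~$Y$ over~$\{H=0\}$ is $r=\ell/\gcd(\ell,e)$. If $r=1$, then~$\ord_HG\geq0$. Suppose that $r>1$, and write $H=y^r$ near a generic point of the ramification divisor. The deck transformation $y\mapsto e^{2i\pi/r}y$ acts on~$A$ as a power of~$\sigma$ of order~$r$. Its eigenvalues are $e^{2i\pi a_j/r}$, $j=1,\dots,n-1$, where $0<a_j<r$ and $a_j$ is prime to~$r$. Its fixed points are isolated, so $\alpha$ contracts $\{y=0\}$ to one of them.

In linear coordinates centered at this point and diagonalizing the action, the components of~$\alpha$ are $y^{a_j}f_j$, where the $f_j$ are local holomorphic functions on~$\CC^n$. The pull-back of the volume form is
$$y^{\sum a_j}\bigwedge_j\left(df_j+\frac{a_j}{r}f_j\frac{dH}H\right).$$
Hence $-\ord_HG\leq(r-\sum a_j)/r$.

The action on $H^1(A,\mathbf{Q})$ is rational. So the numbers $a_j$ and $r-a_j$ take every value prime to~$r$ equally often. Thus $\sum a_j\geq(n-1)\mu(r)$, where $\mu(r)$ is the mean of the integers in~$[1,r/2]$ that are prime to~$r$. Since $1/r\leq e/\ell$, (\ref{eq:weights}) gives
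\begin{equation}\label{eq:bound}\sum\nu_i\leq\max\big\{r-(n-1)\mu(r)\;:\;r\geq2,\;\varphi(r)\mid 2(n-1)\big\}.\end{equation}

For $\varphi(r)\leq6$ we have
$$\begin{array}{c|cccc|cccc|cccc}
r&2&3&4&6&5&8&10&12&7&9&14&18\\ \hline
\mu(r)&1&1&1&1&3/2&2&2&3&2&7/3&3&13/3
\end{array}$$
So the right-hand side of~(\ref{eq:bound}) is $6$ for~$n=3$ and $5$ for~$n=4$. For $n\geq5$, the values of~$r$ in the table contribute at most~$2$.

Let now~$\varphi(r)\geq8$. Then $(n-1)\mu(r)$ is at least the sum~$T(r)$ of the $\varphi(r)/2$ integers in $[1,r/2]$ prime to~$r$. These integers are distinct, and they are odd if $r$ is even. So $T(r)\geq\varphi(r)^2/4$ for $r$ even, and $T(r)\geq\varphi(r)^2/8$ for $r$ odd.

The function $\varphi(r)^2/r$ is multiplicative. At $2,4,8,16,3,9,5,7$ it takes the values $\frac12,1,2,4,\frac43,4,\frac{16}5,\frac{36}7$, and at every other prime power it is at least~$8$. It follows that $T(r)\geq r$, except possibly for $r=15,20,21,24,30,42$. For these, $T(r)=14,20,30,24,32,66$ respectively. Thus $r-T(r)\leq1$ in all cases. For $n\geq5$ we get $\sum\nu_i\leq2$, which is absurd. This proves the first part of the theorem.

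An equation of order~$n$ invariant under $\phi(t)\mapsto\lambda^\nu\phi(\lambda^mt)$, with $\nu$ and~$m$ coprime positive integers, has weights $\nu,\nu+m,\dots,\nu+(n-1)m$. Their sum is at least~$n(n+1)/2$, with equality only for~$\nu=m=1$. By the first part, $n=3$ and the equation has the form~(\ref{eq:chazy}). It is semicomplete, because its restriction to the generic level surface is. So it belongs to Chazy's list, in which only IX and~X give Abelian surfaces~\cite{guillot-chazy}. This proves Theorem~\ref{thm:order}.

\section{Back to Chazy's list}

The place of each of Chazy's equations in Theorem~\ref{thm:main} is given in~\cite{guillot-chazy}. Two points concerning Chazy~XI need to be added to the arXiv version of that article. There, the closure of the generic orbit is listed as a surface for all $k\notin6\ZZ$, and the case $k\in6\ZZ$ is left open. A classical monodromy argument gives the following.

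\begin{prop} For Chazy~XI, the Zariski closure of the generic orbit is a surface if $k\equiv\pm1\pmod6$, and an elliptic curve if $k\equiv2,3,4\pmod6$. If $k\in6\ZZ$, there are multivalued solutions.\end{prop}

\begin{proof} With $\kappa=1-k^2$, the equation says that $Y=\phi'-\frac\kappa4\phi^2$ satisfies~$Y''=6Y^2$. For a generic solution, $Y$ is thus the Weierstrass function~$\wp$ of a curve~$E\simeq E_\rho$. If $k=\pm1$, then $\phi$ is a primitive of~$\wp$, which is transcendental over~$\CC(E)$. Otherwise $\frac\kappa4\phi=-\psi'/\psi$, where $\psi''=\frac14(k^2-1)\wp\psi$.

The quotient of two solutions~$\psi$ defines a singular projective structure on~$E$. It descends to the quotient of~$E$ by its automorphism of order six. There it has three singular points, with exponent differences $1/2$, $1/3$ and~$k/6$. Its monodromy group~$\Gamma$ is generated by elements $a$ and~$b$ of orders $2$ and~$3$. The monodromy around a pole of~$\wp$ is~$(ab)^6$.

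If $k\in6\ZZ$, then $ab$ is unipotent. It is not the identity, since $a$ and~$b$ have different orders. So $(ab)^6\neq1$, and the generic~$\phi$ is multivalued.

If $k\equiv2,3,4$, then $ab$ has order $2$ or~$3$, so $\Gamma$ is finite. Then $\phi$ is algebraic over~$\CC(E)$, and the closure of the orbit is a curve dominating~$E$. It is elliptic by semicompleteness.

If $k\equiv\pm1$, then $ab$ has order~$6$. Suppose that $\Gamma$ is finite. It is then cyclic or dihedral, so $b$ generates a normal subgroup, and $\Gamma$ is cyclic of order~$6$. The monodromy on~$E$ is trivial, and we get a non-constant map $E\to\PP$ with a single critical value. This is impossible. So $\Gamma$ is infinite, and the generic~$\phi$ is transcendental over~$\CC(E)$.
\end{proof}

\end{document}
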